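# Random 5-regular graphs are 3-colourable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random 5-regular graph is asymptotically almost surely 3-colourable. This was previously known only under an unproved "Maximum Hypothesis". We show that non-reconstruction for $q$-colourings of the $d$-regular tree implies $q$-colourability of the random $d$-regular graph, even at criticality, and we apply a recent non-reconstruction theorem for three colours. By a separate argument we decide, for every $q\ge4$, the $q$-colourability of random $d$-regular graphs for all degrees $d$ except one explicit value.

## 1. Introduction

Let $G_{n,d}$ be a uniformly random simple $d$-regular graph on $n$ vertices, with $d\ge3$ fixed and $dn$ even. We write a.a.s. for "with probability tending to 1 as $n\to\infty$". Throughout, $q\ge3$ and
$$\varphi=\log q+\frac d2\log\Big(1-\frac1q\Big).$$

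### Previous results

The first moment shows that a.a.s. $\chi(G_{n,d})>q$ if $\varphi<0$. Ayre, Coja-Oghlan and Greenhill [3] improved this by interpolation. The best known results on the existence of colourings are as follows.

* Shi and Wormald [16] proved that a.a.s. $\chi(G_{n,4})=3$, $\chi(G_{n,6})=4$ and $\chi(G_{n,5})\in\{3,4\}$.
* Krzakala, Pagnani and Weigt [10] predicted that $\chi(G_{n,5})=3$. Díaz, Kaporis, Kemkes, Kirousis, Pérez and Wormald [7] proved this conditionally on their *Maximum Hypothesis*, which says that a certain function attains its maximum at a specified point. They supported the hypothesis with numerical evidence.
* Building on [1, 2], Kemkes, Pérez-Giménez and Wormald [9] proved $q$-colourability for $d<2(q-1)\log(q-1)$.
* Coja-Oghlan, Efthymiou and Hetterich [5] proved it for $d\le(2q-1)\log q-2\log2-o_q(1)$. The error term is not explicit, so this decides no specific pair $(q,d)$.
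* Recent work of Chen, Wang and Zhang [4] gives colourability strictly below a replica symmetry breaking threshold. That threshold is characterised variationally and has the same asymptotics as the bound in [5].

### New results

Let $Z_q(G)$ be the number of proper $q$-colourings of $G$.

**Theorem 1.** *A.a.s. $\chi(G_{n,5})=3$. Moreover, $\frac1n\log Z_3(G_{n,5})\to\frac12\log\frac{32}{27}$ in probability.*

Thus $G_{n,d}$ is a.a.s. 3-colourable if and only if $d\le5$.

Theorem 1 follows from a general principle. Take a uniformly random proper $q$-colouring of the $(d-1)$-ary tree of depth $\ell$. The *posterior* is the conditional law of the root colour given the leaf colours. We say that $(q,d)$ has *non-reconstruction* if the expected total variation distance between the posterior and the uniform law tends to 0 as $\ell\to\infty$.

**Theorem 2.** *If $(q,d)$ has non-reconstruction, then $G_{n,d}$ is a.a.s. $q$-colourable, and $\frac1n\log Z_q(G_{n,d})\to\varphi$ in probability.*

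For general $q$, put
$$c_q=\frac{2\log(q-1)}{\log\frac{(q-1)^2}{q^2-3q+3}},\qquad D_q=\lceil c_q\rceil .$$

**Theorem 3.** *For every $q\ge3$:*

*(i) if $d<D_q$, then $G_{n,d}$ is a.a.s. $q$-colourable;*

*(ii) if $d>D_q$, then $G_{n,d}$ is a.a.s. not $q$-colourable.*

Part (i) is the new bound. Part (ii) is an explicit evaluation of the criterion in [3].

| $q$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|
| $c_q$ (rounded) | 4.82 | 8.74 | 13.35 | 18.46 | 23.96 | 29.79 | 35.90 | 42.26 |
| colourable up to degree [9, 16] | 4 | 6 | 11 | 16 | 21 | 27 | 33 | 39 |
| **colourable up to degree (here)** | **5** | **8** | **13** | **18** | **23** | **29** | **35** | **42** |
| not colourable from degree [3, Table 1] | 6 | 10 | 15 | 20 | 25 | 31 | 37 | 44 |

Theorems 1 and 3 determine $\chi(G_{n,d})$ for every $d$ outside $\{D_q:q\ge4\}=\{9,14,19,24,30,\dots\}$. For example, a.a.s. $\chi(G_{n,7})=\chi(G_{n,8})=4$. We do not decide the exceptional degrees. For sufficiently large $q$, the bound of [5] is stronger than part (i).

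### Method

The main idea comes from Coja-Oghlan, Loick, Mezei and Sorkin [6], who studied the Ising antiferromagnet. Non-reconstruction forces two samples in the planted model to be nearly uncorrelated. Truncating on this event rescues a second moment argument that otherwise fails. A related principle for sofic entropy is due to Shriver [17].

For colourings, this idea gives colourability only with probability $e^{-o(n)}$. The usual way to reach probability $1-o(1)$ is small subgraph conditioning. But $(q,d)=(3,5)$ lies exactly on the Kesten–Stigum line $d-1=(q-1)^2$, where the series (7) required by that method diverges.

We instead use concentration to find an almost proper colouring, and then repair it. The repair uses non-reconstruction a second time. It combines a closure argument in the style of Łuczak [11] with the notion of frozen vertices (see Molloy [12]).

For Theorem 3(i) we treat the overlap matrix one row at a time, as Achlioptas and Naor [2] did, and apply a sharp hypercontractive inequality to each row. Operator norms were used for moment calculations on regular graphs in [8].

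## 2. Preliminaries

We use the configuration model. Put $m=dn/2$, give each vertex $d$ half-edges, and let $M$ be a uniform perfect matching of the $2m$ half-edges. The resulting multigraph $G(M)$ is simple with probability bounded away from 0. Conditioned on being simple, it has the law of $G_{n,d}$. We write $k=q-1$.

### Quoted results

**Theorem A** (OpenAI [14, main theorem, with $b=4$ and $\lambda=-1/2$]). *Proper 3-colourings of the 4-ary tree have non-reconstruction.*

The proof in the preprint [14] is computer-assisted, and we do not reprove it. It is used only to deduce Theorem 1 from Theorem 2.

**Theorem B** (Oleszkiewicz [13] for two points, Wolff [18] for finite spaces). *Let $p=d/(d-1)$ and*
$$\theta=\frac{k^{2/d}-1}{k-k^{2/d-1}}.$$
*Under the uniform probability measure on $[q]$, every real function $f$ satisfies $(\mathbb Ef)^2+\theta\operatorname{Var}f\le\|f\|_p^2$.*

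See also [15, Chapter 10].

**Theorem C** ([3, Theorem 1.1]). *A.a.s. $\chi(G_{n,d})>q$ if, for some $s\in[0,1]$,*
$$\Sigma(s):=\log\sum_{i=1}^q(-1)^{i-1}\binom qi\Big(1-\frac{is}q\Big)^d-\frac d2\log\Big(1-\frac{s^2}q\Big)<0 .$$

**Theorem D** ([19, Theorem 2.19]). *If $f(M)$ changes by at most 2 whenever two pairs of $M$ are re-paired, then $\mathbb P(|f-\mathbb Ef|\ge t)\le2e^{-t^2/(4dn)}$.*

**Theorem E** (small subgraph conditioning, [19, Theorem 4.1]). *Let $X_j$ count the $j$-cycles of $G(M)$, and let $\mu_j=(d-1)^j/(2j)$. Let $Y=Y(M)\ge0$ and $\delta_j\ge-1$. Suppose that for every finite sequence $(b_j)$ of nonnegative integers,*
$$\frac{\mathbb E[Y\prod_j(X_j)_{b_j}]}{\mathbb EY}\to\prod_j\big(\mu_j(1+\delta_j)\big)^{b_j},$$
*and that $\mathbb EY^2/(\mathbb EY)^2\to\exp(\sum_j\mu_j\delta_j^2)<\infty$. Then, conditionally on $X_j=0$ for all $j$ with $\delta_j=-1$, a.a.s. $Y>0$.*

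### The probability that a given map is proper

Inner products and norms on finite sets refer to the uniform probability measure.

Let $H$ be a connected, non-bipartite, $r$-regular graph on $N$ vertices. Let $P$ be its random walk matrix, with eigenvalues $1=\lambda_1>\lambda_2\ge\dots\ge\lambda_N>-1$. Put $C_H=\prod_{i\ge2}(1+\lambda_i)^{-1/2}$.

Label $2m$ half-edges by vertices of $H$, so that $2m\rho(a)/N$ of them have label $a$, and put $\xi=\rho-1$. Let $p_H(m,\rho)$ be the probability that every pair of a uniform perfect matching is labelled by an edge of $H$.

**Lemma 4.** *(a) If $g\ge0$ is positive on the support of $\rho$, then*
$$p_H(m,\rho)\le(2m+1)^N(r/N)^m\langle g,Pg\rangle^m\exp\big(2m\langle\rho,\log(\rho/g)\rangle\big).$$
*(b) There is $\eta>0$ such that, uniformly for $\|\xi\|\le\eta$,*
$$p_H(m,\rho)=(1+o(1))\,C_H\,(r/N)^m\exp\Big(m\langle\xi,P(I+P)^{-1}\xi\rangle+O(\|\xi\|+m\|\xi\|^3)\Big).$$

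*Proof.* Draw $m$ independent ordered pairs $(a_i,b_i)$. Under $\mathbb P_0$ they are uniform on $V(H)^2$. Under $\mathbb P_1$ they are uniform on the directed edges of $H$. Let $F$ be the event that the $2m$ labels have the prescribed counts. Under $\mathbb P_0(\cdot\mid F)$ the labels are in uniformly random order, so Bayes' rule gives
$$p_H(m,\rho)=(r/N)^m\,\mathbb P_1(F)/\mathbb P_0(F).$$

(a) Since $\mathbb E_1\prod_ig(a_i)g(b_i)=\langle g,Pg\rangle^m$, we have $\mathbb P_1(F)\le\langle g,Pg\rangle^me^{-2m\langle\rho,\log g\rangle}$. The standard multinomial bound gives $\mathbb P_0(F)\ge(2m+1)^{-N}e^{-2m\langle\rho,\log\rho\rangle}$.

(b) The count vector is the sum of the i.i.d. vectors $e_{a_i}+e_{b_i}$. Any two vertices of $H$ are joined by a walk of even length. Hence, under either measure, differences of possible summands generate the whole lattice $\{x\in\mathbb Z^N:\sum_ax_a=0\}$.

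For small $f\perp1$ we have $\log\mathbb E_1e^{f(a_1)+f(b_1)}=\langle f,(I+P)f\rangle+O(\|f\|^3)$. So the exponential tilt that makes the prescribed counts the mean is $f=(I+P)^{-1}\xi+O(\|\xi\|^2)$. The lattice local central limit theorem holds uniformly over small tilts. It gives
$$\mathbb P_1(F)=(K_N+o(1))\,m^{-(N-1)/2}C_H\exp\Big(-m\langle\xi,(I+P)^{-1}\xi\rangle+O(\|\xi\|+m\|\xi\|^3)\Big),$$
where $K_N>0$ depends only on $N$. The same formula holds for $\mathbb P_0(F)$, with $P$ replaced by 0 on $1^\perp$ and $C_H$ replaced by 1. Dividing proves (b). ∎

We use two graphs $H$.

* For one map $\sigma:V\to[q]$, take $H=K_q$ and $\rho(i)=q|\sigma^{-1}(i)|/n$. From now on $P$ denotes the walk matrix of $K_q$. It acts as $-1/k$ on $1^\perp$.
* For two maps $\sigma,\tau$, take the tensor product $H=K_q\times K_q$, with walk matrix $Q=P\otimes P$. Here $\rho$ is the *overlap* $\rho_{\sigma\tau}(i,j)=q^2|\sigma^{-1}(i)\cap\tau^{-1}(j)|/n$.

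Fix class sizes $n_1,\dots,n_q\in\{\lfloor n/q\rfloor,\lceil n/q\rceil\}$ with sum $n$. Call $\sigma$ *equitable* if it has these class sizes, and *nearly balanced* if $\|\xi\|\le n^{-2/5}$. Write $Z=Z_q(G(M))$.

Take $g=\rho$ in Lemma 4(a). Since $\langle\rho,P\rho\rangle\le1$, every $\sigma$ is proper with probability at most $n^{O(1)}(k/q)^m$. By Lemma 4(b), an equitable $\sigma$ is proper with probability $\Theta((k/q)^m)$. Hence
$$\mathbb EZ=e^{\varphi n+O(\log n)}.\tag{1}$$
By Hoeffding's inequality, maps that are not nearly balanced contribute $o(\mathbb EZ)$ to this expectation.

Now let $\sigma$ be nearly balanced. Let $R$ be a set of $b=O(1)$ disjoint pairs of half-edges, each pair joining different colours. Then, uniformly,
$$\mathbb P(R\subseteq M\mid\sigma\text{ proper})=(1+o(1))\Big(\frac q{k\,dn}\Big)^b.\tag{2}$$
Indeed, the left side is $(1+o(1))(dn)^{-b}p_{K_q}(m-b,\rho')/p_{K_q}(m,\rho)$ with $\rho'=\rho+O(1/n)$, and Lemma 4(b) applies.

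## 3. Proof of Theorems 1 and 2

In Sections 3.1–3.4 we assume that $(q,d)$ has non-reconstruction. Let $B_\ell(u)$ be the ball of radius $\ell$ about a vertex $u$. It has at most $d^{\ell+1}$ vertices. Let $T_\ell$ be the ball of radius $\ell$ in the $d$-regular tree.

### 3.1 The tree

Colour $T_\ell$ properly and uniformly at random. Let $a_\ell$ be the expected total variation distance between the posterior at its root and the uniform law.

Non-reconstruction is equivalent to saying that, in the $(d-1)$-ary tree, the laws of the leaf colours given different root colours are at total variation distance $o(1)$. The $d$ branches of $T_\ell$ are independent given the root colour, and the leaf law of each is a mixture of such laws. Therefore $a_\ell\to0$.

Call the root of a properly coloured tree of depth $\ell$ *frozen* if every proper colouring with the same colours at depth $\ell$ has the same root colour. Let $\pi_\ell$ be the probability that the root of $T_\ell$ is frozen.

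**Lemma 5.** *There is $c>0$ such that $\pi_\ell\le\exp(-c2^\ell)$ for all large $\ell$.*

*Proof.* Let $p_\ell$ be the corresponding probability for the $(d-1)$-ary tree. The posterior at a frozen root is a point mass, so $p_\ell\to0$.

Suppose that at most one child of the root is frozen in its own subtree. As $q\ge3$, some colour $i$ appears neither on the root nor on a frozen child. Recolour the subtree of each child of colour $i$, keeping its leaves fixed, so that this child changes colour. The root can then take colour $i$. So a frozen root has at least two frozen children.

By colour symmetry, the children are frozen independently, each with probability $p_{\ell-1}$. Thus both $p_\ell$ and $\pi_\ell$ are at most $d^2p_{\ell-1}^2$. In particular $d^2p_\ell\le(d^2p_{\ell-1})^2$. Iterating from a depth at which $d^2p_\ell\le1/2$ proves the lemma. ∎

### 3.2 The planted model

Let $\mathbb P^*$ be the uniform measure on pairs $(M,\sigma)$ such that $\sigma$ is a proper colouring of $G(M)$. Under $\mathbb P^*$, the law of $M$ has density $Z/\mathbb EZ$ with respect to $\mathbb P$. Given $M$, the map $\sigma$ is a uniform proper colouring. Let $\tau$ be a second uniform proper colouring, conditionally independent of $\sigma$ given $M$.

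**Lemma 6.** *Fix $\ell$ and a vertex $u$. Under $\mathbb P^*$, a.a.s. $B_\ell(u)$ induces a tree, and its colouring converges in law to a uniform proper colouring of $T_\ell$.*

*Proof.* Condition on $\sigma$, which is a.a.s. nearly balanced. Explore from $u$ breadth first to depth $\ell+1$, ordering children by half-edge labels. Let $T_{\ell+1}$ have $b$ edges, and fix one of its $k^b$ proper colourings with root colour $\sigma(u)$.

There are $(1+o(1))(dn/q)^b$ mutually exclusive ways for the exploration to produce this coloured tree on distinct vertices. By (2), their total probability is $(1+o(1))k^{-b}$. Summed over the $k^b$ colourings, these outcomes have probability $1-o(1)$. In each of them $B_\ell(u)$ induces a tree. ∎

**Lemma 7.** $\mathbb E^*\|\rho_{\sigma\tau}-1\|^2\to0$.

*Proof.* Put $x_{uv}=\mathbb P^*(\sigma(u)=\sigma(v)\mid M)$. Suppose that $B_\ell(u)$ induces a tree and does not contain $v$. Condition on $M$ and on all colours outside $B_{\ell-1}(u)$. This fixes $\sigma(v)$, and $\sigma(u)$ then has the tree posterior. So $|x_{uv}-1/q|$ is at most the conditional mean, given $M$, of the total variation distance between that posterior and the uniform law.

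By Lemma 6,
$$\limsup_{n\to\infty}\ n^{-2}\sum_{u,v}\mathbb E^*|x_{uv}-1/q|\le a_\ell .$$
This holds for every $\ell$, so the left side is 0. Counting pairs $(u,v)$ with $\sigma(u)=\sigma(v)$ and $\tau(u)=\tau(v)$ now gives
$$\mathbb E^*\|\rho_{\sigma\tau}-1\|^2=q^2n^{-2}\sum_{u,v}\mathbb E^*x_{uv}^2-1\to0.\qquad∎$$

### 3.3 Repairing a colouring

Fix $\ell\ge1$, and put $L=4\ell+1$ and $\beta=2^{-(d+3)L-1}$. Call a multigraph on $n$ vertices *sparse* if every nonempty set $S$ of at most $\beta n$ vertices spans fewer than $(1+1/L)|S|$ edges.

**Lemma 8.** *Under $\mathbb P$, the multigraph $G(M)$ is a.a.s. sparse.*

*Proof.* Let $|S|=s\le\beta n$, and expose the partners of the half-edges of $S$ one at a time. There are at most $ds$ steps. Each creates an edge inside $S$ with conditional probability at most $ds/(dn-2ds)\le2s/n$. So the failure probability is at most
$$\sum_{1\le s\le\beta n}\Big(\frac{en}s\Big)^s2^{ds}\Big(\frac{2s}n\Big)^{(1+1/L)s}=\sum_{1\le s\le\beta n}\Big(e\,2^{d+1}(2s/n)^{1/L}\Big)^s .$$
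The $s$-th term is at most $(e/4)^s$, and it tends to 0 for fixed $s$. Hence the sum tends to 0. ∎

Let $G$ be $d$-regular and let $\sigma:V\to[q]$ be any map. Call a vertex $u$ *flexible* if $B_\ell(u)$ induces a tree, $\sigma$ is proper on this tree, and its root $u$ is not frozen. Both ends of a monochromatic edge are inflexible.

**Lemma 9.** *Let $G$ be simple, $d$-regular and sparse. Suppose that $\sigma$ has $s\le\beta n/L$ inflexible vertices. Then $G$ has a proper $q$-colouring that differs from $\sigma$ on at most $2Ld^{\ell+1}s$ vertices.*

*Proof.* If $s=0$ then $\sigma$ is proper, so assume $s\ge1$.

*Closure.* Start with $S$ equal to the set of inflexible vertices. Whenever some path in $G-S$ with at most $2\ell$ vertices is joined to $S$ by at least two edges, add its vertices to $S$. A single vertex counts as a path.

A step that adds $j$ vertices adds at least $j+1$ edges. After $2s$ steps, $S$ would have at most $Ls$ vertices and would span at least $|S|+s\ge(1+1/L)|S|$ edges. This contradicts sparsity. So the process stops with $|S|\le Ls$, and then:

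$(*)$ Every path in $G-S$ with at most $2\ell$ vertices is joined to $S$ by at most one edge.

By sparsity, every subgraph of $G[S]$ has a vertex of degree at most 2. So $G[S]$ has a proper 3-colouring $\kappa$.

*Resolving conflicts.* By $(*)$, a vertex outside $S$ has at most one neighbour in $S$. Let $U$ be the set of $u\notin S$ that have a neighbour $v\in S$ with $\kappa(v)=\sigma(u)$.

Each $u\in U$ is flexible. So the tree $B_\ell(u)$ has a proper colouring $\sigma^u$ that differs from $\sigma$ at $u$ and agrees with $\sigma$ at distance $\ell$ from $u$. Let $C_u$ be the component of $u$ in the subgraph induced by
$$\{w\in B_\ell(u)\setminus S:\ \sigma^u(w)\ne\sigma(w)\}.$$
Then $C_u$ is a subtree of $B_{\ell-1}(u)$. Each of its vertices is joined to $u$ by a path in $C_u$ with at most $\ell$ vertices. Hence $(*)$ has two consequences:

* $u$ is the only vertex of $C_u$ with a neighbour in $S$;
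* for distinct $u,u'\in U$, the sets $C_u$ and $C_{u'}$ are disjoint and non-adjacent.

Define $\sigma'$ to be $\kappa$ on $S$, $\sigma^u$ on each $C_u$, and $\sigma$ elsewhere. We check every edge.

1. Edges inside $S$ are properly coloured by $\kappa$.
2. Consider an edge $vw$ with $v\in S$ and $w\notin S$. If $w\in U$, then $\sigma'(w)\ne\sigma(w)=\kappa(v)$. Otherwise $w$ lies in no $C_u$, and $\sigma'(w)=\sigma(w)\ne\kappa(v)$.
3. Consider an edge $ww'$ of $G-S$ with $w\in C_u$. Then $w'\in B_\ell(u)$. Either $w'\in C_u$, or $\sigma^u(w')=\sigma(w')=\sigma'(w')$. In both cases $\sigma'$ agrees with the proper colouring $\sigma^u$ at both ends.
4. On every remaining edge, $\sigma'=\sigma$ and both ends are flexible.

So $\sigma'$ is proper. Since $|U|\le d|S|$ and $|C_u|\le d^\ell$, at most $(1+d^{\ell+1})Ls$ colours have changed. ∎

### 3.4 Proof of Theorem 2

Put $\varepsilon=e^{-\ell^2}$. By Lemma 5, $\pi_\ell$ is doubly exponentially small in $\ell$, whereas $\beta$ is only exponentially small. So we may fix an arbitrarily large $\ell$ with
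$$\pi_\ell\le\varepsilon/40,\qquad 2\varepsilon\le\beta/L .$$
Put $\gamma=\varepsilon/(2d^{\ell+1})$ and $\delta=\gamma^2/(20d^2)$.

**Truncation.** Let $\mathcal A$ be the set of matchings $M$ such that:

1. $Z\ge\mathbb EZ/10$;
2. at least half of the proper colourings have at most $\varepsilon n$ inflexible vertices;
3. at least half of the ordered pairs of proper colourings satisfy $\|\rho_{\sigma\tau}-1\|^2\le\delta$.

Under $\mathbb P^*$, condition 1 fails with probability at most $1/10$, because the density is $Z/\mathbb EZ$. By Lemma 6, the expected number of inflexible vertices is $(\pi_\ell+o(1))n$. Two applications of Markov's inequality then show that condition 2 fails with probability at most $1/20+o(1)$. By Lemma 7, condition 3 fails with probability $o(1)$. Thus, for large $n$,
$$\mathbb E[Z1_{\mathcal A}]=\mathbb P^*(\mathcal A)\,\mathbb EZ\ge\tfrac12\mathbb EZ .$$

If $\|\rho-1\|^2\le\delta$, then $\langle\rho,Q\rho\rangle\le1+\delta$. So condition 3, Lemma 4(a) with $g=\rho$, and (1) give
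$$\mathbb E[Z^21_{\mathcal A}]\le n^{O(1)}q^{2n}(k/q)^{2m}e^{\delta m}\le n^{O(1)}e^{\delta dn/2}(\mathbb EZ)^2 .$$
By Cauchy–Schwarz, for large $n$,
$$\mathbb P(\mathcal A)\ge e^{-\delta dn}=e^{-\gamma^2n/(20d)}.\tag{3}$$

**Concentration.** Let $f(M)=\min_{M'\in\mathcal A}|M\setminus M'|$. Theorem D gives
$$\mathbb P(|f-\mathbb Ef|\ge\gamma n/2)\le2e^{-\gamma^2n/(16d)}.$$
Since $f=0$ on $\mathcal A$, the bound (3) forces $\mathbb Ef<\gamma n/2$. So a.a.s. $f(M)\le\gamma n$. By Lemma 8, a.a.s. $G(M)$ is also sparse. Both statements remain true after conditioning on simplicity.

**Repair.** Suppose that $G(M)$ is simple and sparse, and that $M'\in\mathcal A$ satisfies $|M\setminus M'|\le\gamma n$. The multigraph $G(M')$ has at least $\mathbb EZ/20>0$ proper colourings with at most $\varepsilon n$ inflexible vertices. Let $\sigma$ be one of them.

A vertex that is flexible in $G(M')$ stays flexible in $G(M)$, unless its $\ell$-ball in $G(M')$ contains an end of a pair of $M'\setminus M$. So in $G(M)$ the map $\sigma$ has at most $\varepsilon n+2\gamma d^{\ell+1}n=2\varepsilon n$ inflexible vertices. Lemma 9 gives a proper colouring of $G(M)$ within Hamming distance $\alpha n$ of $\sigma$, where $\alpha=4Ld^{\ell+1}\varepsilon$. This proves that $G_{n,d}$ is a.a.s. $q$-colourable.

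**Counting.** A Hamming ball of radius $\alpha n$ in $[q]^n$ has at most $e^{\psi(\alpha)n}$ points, where $\psi(\alpha)\to0$ as $\alpha\to0$. Hence a.a.s.
$$Z_q(G_{n,d})\ge e^{-\psi(\alpha)n}\,\mathbb EZ/20 .$$
Since $\alpha\to0$ as $\ell\to\infty$, this and (1) give the lower bound on $\frac1n\log Z_q(G_{n,d})$. Markov's inequality gives the upper bound. ∎

### 3.5 Proof of Theorem 1

By Theorem A, the pair $(3,5)$ has non-reconstruction. Apply Theorem 2, noting that $\varphi=\log3+\frac52\log\frac23=\frac12\log\frac{32}{27}$. Finally, $G_{n,5}$ a.a.s. contains an odd cycle, because its cycle counts are asymptotically Poisson with unbounded means $\mu_j$ [19]. ∎

## 4. Proof of Theorem 3(i)

Let $d<c_q$ and put $\lambda=1/k$. The hypothesis says that $k^{2/d}>k^2/(k^2-k+1)$. This rearranges to $\theta>\lambda^2$, with $\theta$ as in Theorem B. Expanding Theorem B to second order around $f=1$ gives $\theta\le p-1$. Thus
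$$\lambda^2<\theta\le\frac1{d-1}.\tag{4}$$

**Lemma 10.** *Let $\rho:[q]^2\to[0,\infty)$ have all row means equal to 1, and let $g=\rho^{1-1/d}$. Then $\langle g,Qg\rangle\le1$, with equality only if $\rho\equiv1$.*

*Proof.* Let $\Pi$ be the averaging projection on functions on $[q]$, and put $\Pi'=I-\Pi$. Consider the ranges of the four orthogonal projections
$$\Pi\otimes\Pi,\qquad\Pi'\otimes\Pi,\qquad\Pi\otimes\Pi',\qquad\Pi'\otimes\Pi'.$$
On these, $Q$ acts as $1,-\lambda,-\lambda,\lambda^2$, respectively. The operator $I\otimes(\Pi+\lambda^2\Pi')$ acts as $1,1,\lambda^2,\lambda^2$, so it dominates $Q$.

Write $g_i=g(i,\cdot)$. The row condition says that $\|g_i\|_p=1$. By Theorem B,
$$\langle g,Qg\rangle\le\frac1q\sum_i\big((\mathbb Eg_i)^2+\lambda^2\operatorname{Var}g_i\big)\le1-\frac{\theta-\lambda^2}q\sum_i\operatorname{Var}g_i .$$
The last sum vanishes only if every row of $\rho$ is constant, that is, only if $\rho\equiv1$. ∎

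Let $Y$ count the equitable proper colourings of $G(M)$. Let $W(\rho)$ be the probability that two independent uniform equitable maps have overlap $\rho$. By Lemma 4(b), an equitable map is proper with probability $p_*\sim(1-\lambda)^{-k/2}(k/q)^m$. We have
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}=\sum_\rho W(\rho)\,\frac{p_{K_q\times K_q}(m,\rho)}{p_*^2}.\tag{5}$$
The sum has polynomially many terms. Every $\rho$ in it has row and column means $1+O(1/n)$. Write $\xi=\rho-1$ and fix a small $\eta>0$.

**Terms with $\|\xi\|\ge\eta$.** We have $W(\rho)\le n^{O(1)}e^{-n\langle\rho,\log\rho\rangle}$. Apply Lemma 4(a) with $g=\rho^{1-1/d}$. Since $2m/d=n$, the entropy factors cancel, and the term is at most $n^{O(1)}\langle g,Qg\rangle^m$.

By Lemma 10, continuity and compactness, there is $c(\eta)>0$ such that $\langle g,Qg\rangle\le1-c(\eta)$ for all these terms once $n$ is large. So they contribute $o(1)$.

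**Terms with $\|\xi\|<\eta$.** Let $\mathcal W$ be the $k^2$-dimensional space of matrices with zero row and column sums. On $\mathcal W$ we have $Q=\lambda^2I$. The possible $\xi$ range over a fixed full-rank lattice in $\mathcal W$, scaled by $1/n$ and translated by a vector of norm $O(1/n)$.

Stirling's formula and Lemma 4(b) give, for a constant $C>0$,
$$W(\rho)=(C+o(1))\,n^{-k^2/2}\exp\Big(-\frac n2\|\xi\|^2+O(\|\xi\|+n\|\xi\|^3)\Big),$$
$$\frac{p_{K_q\times K_q}(m,\rho)}{p_*^2}=(1+o(1))(1+\lambda^2)^{-k^2/2}\exp\Big(\frac{\zeta n}2\|\xi\|^2+O(\|\xi\|+n\|\xi\|^3)\Big).$$
Here $\zeta=d\lambda^2/(1+\lambda^2)$, and $\zeta<1$ by (4).

Under $W$, the vector $\sqrt n\,\xi$ therefore converges to a standard Gaussian on $\mathcal W$. For small enough $\eta$, the terms of (5) are $O(n^{-k^2/2}e^{-(1-\zeta)n\|\xi\|^2/4})$. Dominated convergence of the Riemann sums gives
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}\to(1+\lambda^2)^{-k^2/2}(1-\zeta)^{-k^2/2}=\big(1-(d-1)\lambda^2\big)^{-k^2/2}.\tag{6}$$

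**Cycles.** This step is as in [9]. For cycle counts, weighting by $Y$ is the same as conditioning on a fixed equitable $\sigma$ being proper. The graph $K_q$ has $k^j+k(-1)^j$ closed walks of length $j$. So the number of sets of $j$ pairs that form a properly coloured $j$-cycle is
$$(1+o(1))\,\frac1{2j}\Big(\frac{d(d-1)n}q\Big)^j\big(k^j+k(-1)^j\big).$$
By (2), the conditional mean of $X_j$ tends to $\mu_j(1+\delta_j)$, where $\delta_j=k(-\lambda)^j$.

The same count factorises over tuples of vertex-disjoint cycles. If distinct cycles in a tuple intersect, their union has more edges than vertices, so by (2) such tuples contribute $O(1/n)$. This verifies the factorial moment condition of Theorem E. Finally,
$$\sum_{j\ge1}\mu_j\delta_j^2=\frac{k^2}2\sum_{j\ge1}\frac{((d-1)\lambda^2)^j}{j}=-\frac{k^2}2\log\big(1-(d-1)\lambda^2\big),\tag{7}$$
which matches (6).

Only $\delta_1$ equals $-1$. By Theorem E, a.a.s. $Y>0$ given that there are no loops. The same then holds given that $G(M)$ is simple. ∎

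## 5. Proof of Theorem 3(ii)

For $q\le7$ the claim is contained in [3, Table 1], reproduced in Section 1. So let $q\ge8$ and $d\ge c_q+1$. Put
$$\Lambda=\log\frac qk,\qquad u=\frac{2\log q}\Lambda,\qquad\Delta=u-d,\qquad w=\frac{\log q}k,\qquad A=\frac{q^2}k .$$
If $\Delta<0$ then $\varphi<0$, and (1) finishes the proof. So assume $\Delta\ge0$. Then $d\le u\le2q\log q$.

**A bound on $\Delta$.** Let $h(y)=1/\log\frac y{y-1}$. The logarithmic mean is at least the geometric mean, so $h'(y)=h(y)^2/(y(y-1))\ge1$. We have $u=2h(q)\log q$ and $c_q=2h\big(q+\frac1{k-1}\big)\log k$. Hence
$$u-c_q\le2-\frac{2\log k}{k-1}\le2-2w,\qquad\text{so}\qquad0\le\Delta\le1-2w.\tag{8}$$

**Applying Theorem C.** Take $s=1-\frac1{2q}$ and put
$$t=k\Big(\frac{q-2s}{q-s}\Big)^d=\frac{e^{\Delta\Lambda}}A\Big(1+\frac1{2kq}\Big)^{-d}.$$
Then $t\le1/q$ and $At\ge e^{\Delta\Lambda-w}\ge1+\Delta\Lambda-w$.

Consider $d$ independent symbols, each equal to any given colour with probability $s/q$ and blank otherwise. The alternating sum in $\Sigma(s)$ is the probability that some colour is missing. By Bonferroni's inequality, it is at most the sum of its first three terms. Since $(q-3s)(q-s)\le(q-2s)^2$, that sum is at most $q(1-s/q)^d(1-t/2+t^2/6)$. Also,
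$$\frac{(1-s/q)^2}{1-s^2/q}=\frac kq\Big(1+\frac{q(1-s)^2}{k(q-s^2)}\Big)\le\frac kq\Big(1+\frac1{4qk^2}\Big).$$
It follows that $2\Sigma(s)\le\Delta\Lambda+\frac w{2k}-t+\frac{t^2}3$. Multiplying by $A$ and using the bounds on $t$,
$$2A\,\Sigma(s)\le(A-1)\Lambda\Delta-1+w+\frac w2\Big(1+\frac1k\Big)^2+\frac1{3k}.$$
Now $A-1=q+\frac1k$ and $\Lambda\le\frac12(\frac1k+\frac1q)$, so $(A-1)\Lambda\le1+\frac1{2k}+\frac1{k^2}$. With (8), this gives
$$2A\,\Sigma(s)\le\frac1k\Big(\frac56+\frac1k-\frac{\log q}2\Big).$$
For $q\ge8$ the right side is negative, because $\frac56+\frac17<1<\frac12\log8$. Theorem C completes the proof. ∎
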